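\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{A Calabi--Yau threefold whose moduli space is of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simply connected projective Calabi--Yau threefold with
$h^{1,1}=7$ and $h^{2,1}=1$ whose moduli space is, for every polarization,
an open subset of the modular curve $X_0(28)$ of genus two. Thus moduli
spaces of Calabi--Yau threefolds need not be unirational, or even uniruled.
Only finitely many members of our family can be defined over a given number
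field, and none over $\BQ$. In each dimension $n\geq 4$ we also construct
Calabi--Yau manifolds whose moduli space dominates a modular curve of
positive genus, even after birational manifolds are identified.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Calabi--Yau manifold of dimension $n\geq 3$, that is, a simply
connected complex projective manifold with trivial canonical bundle and with
$H^i(X,\cO_X)=0$ for $0<i<n$. Let $L\in H^2(X,\BZ)$ be an ample class. We
write $\cM(X,L)$ for the connected component of the coarse moduli space of
polarized manifolds which contains $(X,L)$. It is quasi-projective by
Viehweg [Vi]. Since the deformations of $X$ are unobstructed, it is a normal
variety of dimension $h^{n-1,1}(X)$.

Families of Calabi--Yau threefolds are usually obtained by varying the
coefficients of some equations, and their moduli spaces are then
unirational. In particular, the one-parameter families studied by Doran and
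Morgan [DM] and by van Straten [vS] all live over the projective line. There
is a parallel expectation in physics. Ooguri and Vafa [OV] proposed that
moduli spaces of string vacua are, in a suitable sense, simply connected,
and Dierigl and Heckman [DH] argued that only modular curves of genus zero
can occur. One is led to the following question.
\medskip

{\bf Question}: {\sl Is the moduli space of a Calabi--Yau threefold always
unirational? In particular, is it a rational curve when $h^{2,1}=1$?}
\medskip

Some care is needed with the polarization, as the case of Enriques surfaces
shows. Their moduli space is rational by a theorem of Kond\=o. However,
Gritsenko and Hulek [GH] proved that for infinitely many numerical
polarizations the polarized moduli space is birational to the level $2$
cover, which Gritsenko had announced to be of general type. A convincing
negative answer should therefore hold for {\em all} polarizations, and for
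abstract isomorphism classes. We prove the following.
\medskip

{\bf Theorem 1}: {\sl There is a connected family of Calabi--Yau threefolds
with $h^{1,1}=7$ and $h^{2,1}=1$ which has the following properties.

(i) Every small deformation of a member is a member, and the isomorphism
classes of the members correspond bijectively to the points of the affine
modular curve $Y_0(28)$.

(ii) For every member $X$ and every ample class $L$, the moduli space
$\cM(X,L)$ is a dense open subset of $Y_0(28)$. For suitable $L$ it is all
of $Y_0(28)$.

In particular $\cM(X,L)$ is a curve of genus $2$.}
\medskip

We know of no earlier Calabi--Yau threefold with $h^{2,1}=1$ whose moduli
curve has positive genus, nor of any non-rigid one whose moduli space was
shown to be of general type.
\medskip

{\bf Corollary 2}: {\sl (i) If one fiber of a smooth projective family over
a unirational variety is a member of this family, then all the fibers are
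isomorphic.

(ii) Up to isomorphism over $\BC$, only finitely many members have a model
over a given number field. No member has a model over $\BQ$.}
\medskip

Theorem 1 concerns isomorphism classes. The birational classes of our
threefolds are parametrized by a rational curve, so the physical
conjectures, in which flops are identified, are not contradicted by it (see
Remark 12). In higher dimensions we can deal with birational classes as
well.
\medskip

{\bf Theorem 3}: {\sl For every $n\geq 4$ there is a Calabi--Yau $n$-fold
$X$ such that, for every ample class $L$, there is a dominant rational map
\[\cM(X,L)\dashrightarrow X_1(6n-13).\]
Very general points which represent birational manifolds have the same
image. The curve $X_1(6n-13)$ has positive genus, so $\cM(X,L)$ is not
unirational.}
\medskip

Our threefolds are birational to quotients of a product $Y\times E$ of a K3
surface and an elliptic curve. Quotients of such products by an involution
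were introduced by Borcea [Bo] and Voisin [Vo]. Livn\'e and Yui [LY] treated
the case where $Y$ is an elliptic modular surface, and Hulek and Verrill
[HV] treated the surface attached to $\Gamma_1(7)$. Dihedral groups whose
rotations act on $E$ by translations appear in the work of Oguiso and
Sakurai [OS] on free quotients. For other families parametrized by Shimura
varieties, see Garbagnati and van Geemen [GG].

We take for $Y$ a torsor of order $2$ under the modular surface for
$\Gamma_1(7)$, and we divide by a dihedral group of order $14$. The torsor
and the element of order $7$ together remove all deformations except those
of $E$, and the quotient remembers a subgroup of order $7$ of $E$. The
resolved quotient is fibered by K3 surfaces, with four singular fibers
indexed by $E[2]$. Flops give four different models of such a fiber. We use
each model once, so that the threefold also remembers a basis of $E[2]$.

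This paper is organized as follows. In Section 2 we construct the surface
$Y$. In Section 3 we construct the threefolds and compute their cohomology.
In Section 4 we determine when two of them are isomorphic, and we prove
Theorem 1 and Corollary 2. Section 5, which is independent of the others,
contains the proof of Theorem 3. Cohomology has rational coefficients unless
we say otherwise.

\section{An extremal K3 surface}

Let $J\to\BP^1$ be the elliptic modular surface attached to $\Gamma_1(7)$
(see [Sh1], and [LY], Sections 2 and 4). It is the K3 surface with
Weierstrass equation
\[y^2+(1+t-t^2)xy+(t^2-t^3)y=x^3+(t^2-t^3)x^2 .\]
Its singular fibers are three of type $I_7$ and three of type $I_1$, and the
section $P=(0,0)$ has order $7$.

By the Shioda--Tate formula $J$ has Picard number $20$ and finite
Mordell--Weil group. The square of the order of this group divides $7^3$.
Hence the group is generated by $P$, and the transcendental lattice $T(J)$
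has rank $2$ and discriminant $7$. If $P$ meets the $i$th fiber of type
$I_7$ in the component numbered $k_i\in\{0,\dots,6\}$, the height formula
[Sh2] reads
\[0=4+2(P\cdot O)-\sum_{i=1}^3 \frac{k_i(7-k_i)}{7}.\]
Each term of the sum is at most $12/7$, so no $k_i$ is zero. Thus
translation by $P$ permutes the components of each $I_7$ fiber transitively.

By Ogg--Shafarevich theory ([Hu], Chapter 11, Section 5, and Chapter 18,
Section 1), the locally trivial torsors under $J\to\BP^1$ are classified,
functorially, by
\begin{equation}\label{sha}
\operatorname{Br}(J)\simeq\Hom(T(J),\BQ/\BZ)\simeq(\BQ/\BZ)^2 .
\end{equation}
The minimal model of such a torsor is a projective K3 surface with a genus
one fibration, locally isomorphic to $J$ over $\BP^1$. It has a section only
if its class is zero.

We fix a class of order $2$, and we let $t:Y\to\BP^1$ be the corresponding
K3 surface. Let $\sigma$ be the automorphism of $Y$ given by translation by
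$P$. Since the class has order $2$, the torsor $\Pic^2$ of the generic fiber
has a rational point $b$. The formula $r(y)=b-y$ defines a birational, hence
biregular, involution of $Y$. We have $r\sigma r=\sigma^{-1}$, so that
\[G=\langle\sigma,r\rangle\]
is dihedral of order $14$. The holomorphic $2$-form of $Y$ is fixed by
$\sigma$ and is multiplied by $-1$ by $r$.

Let $F\in H^2(Y)$ be the class of a fiber, let $T\subset H^2(Y)$ be the
transcendental part, and put $W=H^2(Y)^G$.
\medskip

{\bf Proposition 4}: {\sl (1) The fixed locus of $r$ is a smooth irreducible
rational curve $C$, of degree $4$ over $\BP^1$.

(2) We have $H^2(Y)^\sigma=W\oplus T$. Both summands have dimension $2$, and
$r$ acts on $T$ by $-1$. The space $W$ is spanned by $F$ and an ample class.

(3) There is an automorphism $\gamma$ of $Y$ which permutes the fibers,
commutes with $r$, acts trivially on $W$, and satisfies
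$\gamma\sigma\gamma^{-1}=\sigma^2$.}
\medskip

{\bf Proof}: (1) The fixed locus of an anti-symplectic involution is smooth
of pure dimension one. Over a small disc we may identify $Y$ with $J$, and
$b$ with a local section. The component groups of the fibers have odd order,
so multiplication by $2$ on the N\'eron model is \'etale and surjective.
Hence $b$ is locally divisible by $2$. After a change of origin, $(Y,r)$ is
therefore isomorphic to $(J,-1)$ over the disc.

It follows that $C$ contains no component of a fiber, that it has degree $4$
over $\BP^1$, and that it is unramified away from the six singular fibers.
At a fiber $I_m$ with $m=1$ or $7$, the monodromy acts on the $2$-torsion by
$\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$, which is a
transposition of the four points. So $C$ has Euler number $4\cdot2-6=2$.

It remains to show that $C$ is connected. It has no component of degree $1$,
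since $Y$ has no section. Suppose that it has a component of degree $2$. The
difference of the two points of this component in a fiber is then a
well-defined section of $J$ of order $2$. There is no such section.

(2) The surface $Y$ has the same singular fibers as $J$, so it has Picard
number $20$ and $\dim T=2$. The actions of $\sigma$ and $r$ on $T$ are
determined by their actions on the $2$-form. Let $H$ be a $G$-invariant
ample class. Then $\NS(Y)\otimes\BQ$ is the direct sum of
$\langle F,H\rangle$ and the $18$-dimensional space spanned by the
differences of two components of a fiber. The latter space has no non-zero
$\sigma$-invariant vector, and (2) follows.

(3) The diamond operator $\langle2\rangle$, or its inverse, gives an
automorphism $\gamma_0$ of $J$ of order $3$ which permutes the fibers,
preserves the zero section, and carries $P$ to $2P$. A definite lattice of
rank $2$ and discriminant $7$ has no isometry of order $3$. Hence $\gamma_0$
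acts trivially on the group (\ref{sha}). So there is an automorphism
$\gamma$ of $Y$ with $\gamma(y+j)=\gamma(y)+\gamma_0(j)$ for $j$ in the
fiber of $J$ acting on $y$. It conjugates $\sigma$ to $\sigma^2$.

The automorphism $\gamma r\gamma^{-1}r$ preserves each fiber and commutes
with translations. Thus it is the translation by a section of $J$, that is,
a power of $\sigma$. All the involutions of $G$ are conjugate under
$\langle\sigma\rangle$. Multiplying $\gamma$ by a power of $\sigma$, we may
therefore assume that it commutes with $r$. Finally, $\gamma$ induces an
isometry of the hyperbolic plane $W$ which fixes the isotropic vector $F$,
and such an isometry is the identity. \qed
\medskip

{\bf The quotient surface}: The surface $R=Y/\langle r\rangle$ is smooth,
and its general fiber over $\BP^1$ is a rational curve. The class $K_R$
pulls back to $-C$. Hence $K_R^2=-1$ and $b_2(R)=11$.

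Number the components $\Theta_j$, $j\in\BZ/7\BZ$, of an $I_7$ fiber
cyclically so that $r(\Theta_j)=\Theta_{-j}$. The corresponding fiber of $R$
is a chain of smooth rational curves $e_1,e_2,e_3,e_4$, which pull back to
\[\Theta_0,\qquad\Theta_1+\Theta_{-1},\qquad\Theta_2+\Theta_{-2},
\qquad\Theta_3+\Theta_{-3}.\]
Their self-intersections are therefore $-1,-2,-2,-1$. Apart from these three
chains, all the fibers of $R$ are irreducible. We define smooth surfaces
\[R=R^{(0)}\to R^{(1)}\to R^{(2)}\to R^{(3)}\]
by contracting first the three curves $e_1$, then the three curves $e_4$,
and then the three curves $e_2$. Thus
\begin{equation}\label{betti}
b_2(R^{(k)})=11-3k .
\end{equation}

Let $H\in W$ be any class with $H\cdot F=14$. We also write $H$ for the
class on $R$ which pulls back to it. Since $H$ is $\sigma$-invariant, we
have $H\cdot\Theta_j=2$ for every $j$. Hence the degrees of $H$ on
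$e_1,\dots,e_4$ are $1,2,2,2$. The push-forward of $H+sK_R$ to $R^{(k)}$ has
degree $7-2s$ on a full fiber. Its degrees on the remaining components of
the chains are given in Table 1. They are all positive when $s$ lies in the
interval $U_k$ of the last column.
\[
\begin{array}{|c|c|c|c|c|c|}\hline\hline
k & e_1 & e_2 & e_3 & e_4 & U_k\\ \hline
0 & 1-s & 2   & 2    & 2-s & 0<s<1\\ \hline
1 &     & 3-s & 2    & 2-s & 1<s<2\\ \hline
2 &     & 3-s & 4-s  &     & 2<s<3\\ \hline
3 &     &     & 7-2s &     & 3<s<7/2\\ \hline\hline
\end{array}
\]
\centerline{Table 1: Degrees of $H+sK_R$ on the surfaces $R^{(k)}$.}

\section{The one-parameter examples}

Let $E$ be an elliptic curve, let $Q\in E$ be a point of order $7$, and let
$a_1,a_2$ be a basis of $E[2]$. Put $a_0=0$ and $a_3=a_1+a_2$. We let $G$
act on $E$ by
\[\sigma(z)=z+Q,\qquad r(z)=-z,\]
and diagonally on $Y\times E$. The points of $E$ with non-trivial stabilizer
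form the four orbits $a_k+\langle Q\rangle$, and their stabilizers have
order $2$. Hence the points of $Y\times E$ with non-trivial stabilizer form
$28$ disjoint rational curves, the translates of the curves
$C\times\{a_k\}$.

We blow up these curves and divide by $G$. The result is a smooth projective
threefold $X_0$. It is the crepant resolution of four curves of transversal
$A_1$ singularities in $(Y\times E)/G$. There are two fibrations
\[t:X_0\to\BP^1,\qquad u:X_0\to E/G\simeq\BP^1,\]
and we denote the classes of their fibers by $F_t$ and $F_u$. The fibers of
the map $(t,u):X_0\to\BP^1\times\BP^1$ are curves.

The smooth fibers of $u$ are isomorphic to $Y$. There are four singular
fibers, one over the image $u_k$ of each $a_k$, and they have the form
\[2R_k+D_k .\]
Here $R_k\simeq R$, and the exceptional divisor $D_k$ is a $\BP^1$-bundle
over $C$. If $\ell$ is a fiber of $D_k\to C$, then $R_k\cdot\ell=1$ and
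$D_k\cdot\ell=-2$. Each class $H\in W$ descends to $(Y\times E)/G$ and so
gives a class on $X_0$, again called $H$. It has degree $0$ on $\ell$, and
its restriction to $R_k$ is the class $H$ of Section 2. In this notation
$F=F_t$.

We shall use the following lemma of Nori ([N], Lemma 1.5). If a proper
surjective morphism of smooth varieties has connected fibers, and is smooth
at some point of each fiber, then the kernel of the map on fundamental
groups is the image of the fundamental group of a general fiber.
\medskip

{\bf Proposition 5}: {\sl The threefold $X_0$ is Calabi--Yau. We have
\[H^2(X_0)=W\oplus\BQ F_u\oplus\bigoplus_{k=0}^3\BQ R_k,\qquad
H^3(X_0)=T\otimes H^1(E).\]
In particular $h^{1,1}=7$ and $h^{2,1}=1$.}
\medskip

{\bf Proof}: The holomorphic $3$-form of $Y\times E$ is $G$-invariant, and
the resolution is crepant. So the canonical bundle is trivial. Nori's lemma,
applied to $u$, shows that $X_0$ is simply connected.

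The cohomology is computed from the K\"unneth formula, as in [Vo] and in
[LY], Section 3. The blown-up curves are rational, so they contribute the
four classes $D_k=F_u-2R_k$ to $H^2$ and nothing to $H^3$. On $H^1(E)$ the
element $\sigma$ acts trivially and $r$ acts by $-1$. Proposition 4 (2) now
gives
\[H^2(Y\times E)^G=W\oplus H^2(E),\qquad
H^3(Y\times E)^G=T\otimes H^1(E).\]
All the classes in $H^2(X_0)$ are algebraic, so $H^2(X_0,\cO)=0$. \qed
\medskip

{\bf Flops}: Let $S$ be a smooth surface in a smooth proper threefold with
trivial canonical bundle, so that $S|_S=K_S$. Let $e\subset S$ be a
$(-1)$-curve. Its normal bundle in the threefold is an extension of
$\cO(-1)$ by $\cO(-1)$, hence is $\cO(-1)^2$. We may therefore blow up $e$
and contract the exceptional quadric in the other direction, onto a curve
$e^+$. This is the Atiyah flop, which a priori gives a smooth algebraic
space.

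We identify divisor classes with their strict transforms. Then
$A\cdot e^+=-A\cdot e$ for every class $A$. If $A\cdot e=0$, the two
pull-backs of $A$ to the blow-up agree, so the degree of $A$ on any other
curve is unchanged. The strict transform $S^+$ is the blow-down of $S$ along
$e$. The class $A|_{S^+}$ is the push-forward of $A|_S$, because the two
agree outside a point. The flop preserves the fundamental group, the
triviality of the canonical bundle, and the Hodge structures $H^2$ and
$H^3$.

For each $k=0,1,2,3$ we now flop, in order, the $3k$ curves of $R_k$ which
are contracted by $R\to R^{(k)}$. We call the result
\[X=X(E,Q,a_1,a_2).\]
All the flopped curves lie in fibers of $(t,u)$. So $t$ and $u$ are still
morphisms on $X$, and the fibers of $(t,u)$ are still curves. The divisor
$R_k\subset X$ is isomorphic to $R^{(k)}$.
\medskip

{\bf Proposition 6}: {\sl Let $H\in W$ be ample on $Y$ with $H\cdot F=14$,
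and choose rational numbers $s_k\in U_k$. Then the class $H+\sum s_kR_k$ on
$X$ is ample relative to $(t,u)$. Hence $X$ is a projective Calabi--Yau
threefold, and Proposition 5 holds for $X$.}
\medskip

{\bf Proof}: It suffices to check that the class is positive on every
irreducible curve in a fiber of $(t,u)$. This is clear in the smooth fibers
of $u$. So we fix one singular fiber of $u$ and write $R$ for its double
component, at every stage of the flopping. We call an irreducible curve in
this fiber {\em vertical} if $t$ is constant on it. Put $L_s=H+sR$. We claim
that after the first $j$ triples of flops, $L_s$ is positive on all vertical
curves for $s\in U_j$.

For the vertical curves contained in $R$ this is Table 1. When $j=0$ the
other vertical curves are the curves $\ell$, and $L_s\cdot\ell=s>0$.

Assume the claim for some $j\leq2$. A curve not contained in $R$ has
non-negative intersection with $R$, so its degree does not decrease when $s$
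increases. Together with Table 1, this shows that $L_{j+1}$ has degree zero
on the three curves to be flopped next, and positive degree on all the other
vertical curves. These positive degrees are unchanged by the flops. Hence
the old vertical curves not contained in $R$ have positive degree for all
$s\geq j+1$. Each new curve $e^+$ satisfies $L_{j+1}\cdot e^+=0$ and
$R\cdot e^+=1$, so it has positive degree for all $s>j+1$. This proves the
claim for $j+1$. \qed
\medskip

Let $\cB$ be the affine modular curve of $\Gamma_1(7)\cap\Gamma(2)$. It is
connected, and it is the fine moduli space of the data $(E,Q,a_1,a_2)$.
\medskip

{\bf Proposition 7}: {\sl The threefolds $X(E,Q,a_1,a_2)$ form a smooth
projective family over $\cB$, which is a universal deformation of each of
its fibers. The monodromy on $H^2$ is trivial. The monodromy on $H^3$ has
infinite order around each cusp.}
\medskip

{\bf Proof}: We apply the construction to the universal elliptic curve. All
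the centers of the blow-ups and flops are smooth families of rational curves
over $\cB$, so we obtain a smooth proper family. It is projective by
Proposition 6. The descriptions of $H^2$ and $H^3$ in Proposition 5 hold for
the local systems, with $W$ and $T$ constant. This gives the statements
about monodromy.

The line $H^{3,0}(X)=T^{2,0}\otimes H^{1,0}(E)$ has non-zero derivative at
every point of $\cB$. So the Kodaira--Spencer map is everywhere non-zero. It
is an isomorphism, because $h^1(X,T_X)=h^{2,1}(X)=1$. \qed

\section{The moduli curve}

We first show that the fibration $u$ is determined by the variety $X$.
\medskip

{\bf Lemma 8}: {\sl Let $A\in H^2(X)$ be a nef class with $A^2=0$. Then $A$
is a multiple of $F_t$ or of $F_u$.}
\medskip

{\bf Proof}: Write $A=H+cF_u+\sum s_kR_k$ with $H\in W$. Restricting to a
smooth fiber of $u$, we see that $H$ is nef on $Y$ and that $H^2=0$.

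Suppose first that $H\cdot F>0$. After scaling we may assume that
$H\cdot F=14$, so that Table 1 applies. We look at the fiber over $u_1$, in
which exactly the three curves $e_1$ were flopped, and we put $s=s_1$. We
have $A\cdot e_1^+=s-1$ and $A\cdot e_4=2-s$. Hence $1\leq s\leq2$. On $R$
we have $H^2=0$ and $K_R^2=-1$. Moreover $H\cdot K_R\leq 0$, because $K_R$
pulls back to $-C$. The restriction of $A$ to $R_1\simeq R^{(1)}$ is the
push-forward of $H+sK_R$. Therefore
\[A^2\cdot R_1=(H+sK_R)^2+3(1-s)^2\leq -s^2+3(s-1)^2 .\]
The right-hand side equals $2(s-1)(s-2)-1$, which is negative. This
contradicts $A^2=0$.

Hence $H\cdot F=0$, and $H=dF$ for some $d$ by the Hodge index theorem. A
general fiber of $R_k\to\BP^1$ and a general curve $\ell\subset D_k$ are
disjoint from the flopped curves. The degrees of $A$ on them are $-2s_k$ and
$s_k$. So $s_k=0$ for all $k$. Finally $0=A^2=2cd\,F_t\cdot F_u$ gives
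$cd=0$. \qed
\medskip

{\bf Lemma 9}: {\sl The bilinear form $(A,A')\mapsto A\cdot A'\cdot F_u$ on
$H^2(X)$ has rank $2$. The corresponding form for $F_t$ has rank at least
$4$.}
\medskip

{\bf Proof}: The first form is induced by the intersection form on $W$. A
general fiber of $t$ meets $D_k$ in four curves $\ell$. Hence
$D_j\cdot D_k\cdot F_t=-8\delta_{jk}$. \qed
\medskip

{\bf Proposition 10}: {\sl The threefolds $X=X(E,Q,a_1,a_2)$ and
$X'=X(E',Q',a_1',a_2')$ are isomorphic if and only if there is an
isomorphism of elliptic curves $E\to E'$ which carries $\langle Q\rangle$ to
$\langle Q'\rangle$ and $a_k$ to $a_k'$ for $k=1,2$. The ``only if'' part
also holds when $X$ and $X'$ are built from different choices of $(Y,r)$.}
\medskip

{\bf Proof}: The automorphisms $(1,-1)$ and $(\gamma,1)$ of $Y\times E$
conjugate the group defined by $Q$ to the groups defined by $-Q$ and by
$4Q$. The induced isomorphisms of the threefolds $X_0$ preserve each divisor
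$R_k$ and each of the triples of curves $e_j$ in it. So they extend over the
flops. Since $-1$ and $4$ generate $(\BZ/7\BZ)^\times$, this proves the
``if'' part. We note that these isomorphisms respect the description of
$H^2$ in Proposition 5, because $\gamma$ acts trivially on $W$.

Conversely, let $\varphi:X\to X'$ be an isomorphism. By Lemmas 8 and 9, the
class $\varphi^*F_{u'}$ is a multiple of $F_u$. So $u$ and $u'\circ\varphi$
contract the same curves. Their fibers are connected, and hence $\varphi$
induces an isomorphism $E/G\to E'/G$. This isomorphism matches the singular
fibers. By (\ref{betti}), the double component of the fiber over $u_k$ has
second Betti number $11-3k$. Hence $u_k$ is sent to $u_k'$ for each $k$.

Over the complement of the points $u_k$, the fibration $u$ is the bundle
with fiber $Y$ associated to the $G$-covering $E\to E/G$. The group $G$ acts
faithfully on $H^2(Y)$, since $\sigma$ moves the fiber components and the
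involutions act on $T$ by $-1$. So this covering is the one defined by the
kernel of the monodromy of $R^2u_*\BQ$. It follows that the isomorphism
$E/G\to E'/G$ lifts to an isomorphism of curves $\psi:E\to E'$, which
conjugates one group of deck transformations to the other.

Write $\psi=\psi_0+\psi(0)$, where $\psi_0$ is a homomorphism. Comparing the
translations in the two groups gives
$\psi_0\langle Q\rangle=\langle Q'\rangle$. Since $u_k$ goes to $u'_k$, we
have $\psi(a_k)\in a_k'+\langle Q'\rangle$ for all $k$. For $k=0$ this says
that $\psi(0)\in\langle Q'\rangle$. Hence
\[\psi_0(a_k)-a_k'\in\langle Q'\rangle\cap E'[2]=0,\]
and $\psi_0$ is the required isomorphism. \qed
\medskip

{\bf Lemma 11}: {\sl The coarse moduli curve of elliptic curves with a
subgroup of order $7$ and a basis of the $2$-torsion is isomorphic over
$\BQ$ to $Y_0(28)$. It has genus $2$.}
\medskip

{\bf Proof}: This is classical. A basis $a_1,a_2$ of $E[2]$ determines the
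cyclic isogeny $E/\langle a_1\rangle\to E\to E/\langle a_2\rangle$ of degree
$4$, and it can be recovered from this isogeny. Subgroups of order $7$ are
carried along by isogenies of degree $2$. The group $\Gamma_0(28)$ has index
$48$, six cusps, and no elliptic points. So the genus is $1+48/12-6/2=2$.
\qed
\medskip

{\bf Proof of Theorem 1}: Part (i) follows from Propositions 6, 7 and 10 and
Lemma 11.

For part (ii), the space $\cM=\cM(X,L)$ is a connected normal curve. By
Proposition 7 the class $L$ extends over the whole family. It is ample over
a non-empty Zariski open set $\cB_L\subset\cB$, and we obtain a morphism
$\cB_L\to\cM$. The isomorphisms in the first part of the proof of
Proposition 10 preserve $L$. Hence two points of $\cB_L$ have the same image
in $\cM$ exactly when they have the same image in $Y_0(28)$. Thus $\cM$ is a
smooth curve birational to $X_0(28)$, and so it is an open subset of
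$X_0(28)$.

Suppose that $\cM$ contains a cusp. The universal deformation of the
corresponding threefold is a smooth family over a disc. After a finite base
change it agrees with our family over the punctured disc, because polarized
Calabi--Yau manifolds have finite automorphism groups. Then the monodromy on
$H^3$ around a cusp has finite order, contrary to Proposition 7. So
$\cM\subset Y_0(28)$. If $L$ is ample on every fiber of the family, then
$\cB_L=\cB$ and $\cM=Y_0(28)$. Such an $L$ exists because the family is
projective. \qed
\medskip

{\bf Proof of Corollary 2}: (i) A relatively ample class gives a morphism
from the base to some $\cM(X,L)$. A morphism from a unirational variety to a
curve of genus $2$ is constant.

(ii) Let $X$ correspond to $x\in Y_0(28)$, and let $\theta$ be a field
automorphism of $\BC$. The pair $(J,P)$ is defined over $\BQ$. Hence the
conjugate $X^\theta$ is given by our construction, applied to the point
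$\theta(x)$ and to a possibly different pair $(Y,r)$. If $X$ has a model
over a subfield $K$ of $\BC$, then $X^\theta\simeq X$ for all $\theta$
fixing $K$. Proposition 10 then gives $\theta(x)=x$, so that
$x\in Y_0(28)(K)$. For a number field $K$ this set is finite by Faltings'
theorem [F]. For $K=\BQ$ it is empty, since no elliptic curve over $\BQ$ has
a rational cyclic isogeny of degree $28$ (see [Ke]). \qed
\medskip

{\bf Remark 12}: {\sl The threefold $X$ is birational to $X_0$, which
depends only on the point $(E,\langle Q\rangle)$ of the rational curve
$Y_0(7)$. So the flops are essential. We do not know whether the birational
classes in a complete family of projective Calabi--Yau threefolds can fail
to be parametrized by a unirational variety.}

\section{Examples in higher dimensions}

Fix $n\geq4$ and put $N=6n-13$. Let $S$ be the blow-up of $\BP^2$ at nine
distinct points of a smooth cubic. Let $\Gamma\in|-K_S|$ be the strict
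transform of the cubic, with equation $s_0=0$, and put
\[\eta=\cO_\Gamma(-K_S)\in\Pic^0(\Gamma).\]
If $\eta^j$ is non-trivial for $1\leq j\leq m$, then restriction to $\Gamma$
shows that $H^0(-jK_S)=\BC s_0^j$ for these $j$.

We take $\eta$ of exact order $N$. Then $S$ is a Halphen surface of index
$N$ (see [CD], Section 2). The space $H^0(-NK_S)$ has a basis $s_0^N,s_1$,
and it defines a genus one fibration with multiple fiber $N\Gamma$. We also
have $H^1(-K_S)=0$. Since $\Gamma$ is the only anticanonical curve, $S$
determines the point $(\Pic^0(\Gamma),\eta)$ of $Y_1(N)$. Every point of
$Y_1(N)$ occurs. For a very general choice of the nine points, the only
classes which restrict trivially to $\Gamma$ are the multiples of $NK_S$. In
that case every effective divisor $A$ with $A\cdot K_S=0$ is linearly
equivalent to a multiple of $K_S$.

Let
\[V=\cO_S(-K_S)\oplus\cO_S^{\,n-3},\qquad\pi:B=\BP(V)\to S,\]
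and let $\xi$ be the tautological class, with $\pi_*\cO(\xi)=V$. Then $B$ is
a rational variety of dimension $n-1$, and
\[-K_B=(n-2)\xi,\qquad -6K_B=(N+1)\xi .\]
The fiber coordinates are a section $z_0$ of $\xi+\pi^*K_S$ and sections
$z_1,\dots,z_{n-3}$ of $\xi$. The system $|N\xi|$ has no base points. A
general fiber of the associated fibration is a curve which $\pi$ maps onto a
smooth member of $|-NK_S|$. In particular the Iitaka dimension $\kappa(\xi)$
is $n-2$. Let $\Gamma_0\subset B$ be the curve $s_0=z_1=\dots=z_{n-3}=0$.

We consider the Weierstrass models $\rho:X\to B$ given by
\begin{equation}\label{weier}
y^2=x^3+f_4x+f_6,\qquad f_j\in H^0(B,-jK_B),
\end{equation}
and we denote the zero section by $\Sigma$. Let $\cH$ be the space of all
choices of the nine points and of $(f_4,f_6)$ for which $X$ is smooth. The
configurations of points form an irreducible variety, since the ninth point
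is determined by the other eight, the cubic and $\eta$. So $\cH$ is open in
a vector bundle over an irreducible variety.
\medskip

{\bf Lemma 13}: {\sl The space $\cH$ is not empty, and its members are
Calabi--Yau $n$-folds. Every small deformation of a member is a member.}
\medskip

{\bf Proof}: The base locus of $|(N+1)\xi|$ is $\Gamma_0$. The section
$s_0s_1z_0^{N+1}$ has non-zero differential at every point of $\Gamma_0$. By
Bertini's theorem a general $f_6$ therefore defines a smooth divisor, and
then (\ref{weier}) is smooth for $f_4=0$.

For any smooth member the canonical bundle is trivial, and
$R^1\rho_*\cO_X=\cO(K_B)$. Hence $H^i(\cO_X)=0$ for $0<i<n$. Both $f_4$ and
$f_6$ vanish on $\Gamma_0$, so $\rho$ has cuspidal fibers. These are simply
connected, and so the fundamental group of a nearby smooth fiber dies in
$X$. By Nori's lemma $X$ is simply connected.

Let $X'$ be a small deformation of $X$. We use Horikawa's theorem ([Ho],
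Theorem 8.1): a morphism $g:Z_1\to Z_2$ of compact complex manifolds extends
to any small deformation of $Z_1$, with a deformed target, if
$H^i(T_{Z_2})\to H^i(g^*T_{Z_2})$ is surjective for $i=1$ and injective for
$i=2$. By the Leray spectral sequence this applies to $\pi$. It also applies
to $\rho$, because
\[H^0(B,T_B\otimes R^1\rho_*\cO_X)=H^0(B,\Omega_B^{n-2})=0 .\]
We obtain morphisms $X'\to B'\to S'$.

A submanifold whose normal bundle has $H^1=0$ persists under small
deformations [Ko]. This applies to $\Sigma$, to $\Gamma$, and to the nine
exceptional curves of $S$. So $S'$ is again the blow-up of nine points on a
smooth cubic. The morphism $X'\to B'$ is flat, with integral fibers of
arithmetic genus one, and it has a section with normal bundle $K_{B'}$.
Hence it is a Weierstrass model of the form (\ref{weier}). The class $\xi$
extends to $B'$, so $B'=\BP(V')$ for a deformation $V'$ of $V$. Since
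$H^1(S,\operatorname{End}V)=0$, we have
$V'\simeq\cO(-K_{S'})\oplus\cO^{\,n-3}$.

It remains to show that the bundle $\eta'$ of $S'$ has order $N$. Suppose
not. As $\eta'$ is close to $\eta$, its order is then infinite or greater
than $N+1$. So the coefficients $f_4',f_6'$ are homogeneous polynomials in
$s_0'z_0,z_1,\dots,z_{n-3}$, of degrees $4(n-2)$ and $N+1$. Both vanish to
order at least $2$ along $\Gamma_0'$. Then $X'$ is singular, a
contradiction. \qed
\medskip

{\bf Lemma 14}: {\sl Let $X$ be a very general member of $\cH$, and let $X'$
be any member. If $X$ and $X'$ are birational, then $S\simeq S'$.}
\medskip

{\bf Proof}: Restrict $X$ to a very general line in a very general fiber of
$\pi$. The result is a very general Weierstrass surface over $\BP^1$ with
$\chi(\cO)=n-2\geq2$. Such a surface has Picard number $2$. This is
classical for K3 surfaces, and is a theorem of Cox [C] when
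$\chi(\cO)\geq3$. So it has no non-zero section, and it follows that $\rho$
has trivial Mordell--Weil group. The fibers of $\rho$ are integral. Omitting
pull-backs from the notation, we conclude that
\begin{equation}\label{pic}
\Pic X=\BZ\Sigma\oplus\BZ\xi\oplus\Pic S .
\end{equation}

Let $D$ be the class of a non-empty linear system without fixed components,
and assume that $\kappa(D)\leq2$. We claim that $D$ lies in $\Pic S$ or in
the plane spanned by $\xi$ and $K_S$.

Write $D=m\Sigma+D_B$ with $D_B\in\Pic B$. Restriction to a general fiber of
$\rho$ gives $m\geq0$, and restriction to $\Sigma$ shows that $D_B+mK_B$ is
effective. Suppose that $m>0$. The coordinate $x$ gives a section of
$2\Sigma-2K_B$ which is not pulled back from $B$. Hence
\[\kappa(D)\geq\kappa(\Sigma-K_B)\geq\kappa(-K_B)+1=n-1\geq3,\]
which is excluded. So $D=a\xi+A$ with $A\in\Pic S$, and restriction to a
general fiber of $\pi$ gives $a\geq0$.

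The divisor $z_0=0$ of $B$ is $S\times\BP^{n-4}$, and $\xi$ is trivial on
its slices $S\times\{\mathrm{pt}\}$. This divisor is not a fixed component,
so $A$ is effective. Suppose that $a>0$ and $A\cdot K_S\neq0$. Then $A$ has
positive degree on the general fiber of the fibration defined by $|N\xi|$.
So $a\xi+A$ is big on $B$, and again $\kappa(D)=n-1\geq3$. Hence either
$a=0$, or $A\cdot K_S=0$ and $A$ is a multiple of $K_S$. This proves the
claim.

Now let $\varphi:X\dashrightarrow X'$ be birational. The canonical bundles
are trivial, so $\varphi$ is an isomorphism in codimension one. The claim
therefore applies to $\varphi^*A'$ for every very ample class $A'$ on $S'$.
These classes are Zariski dense in a subspace of dimension $10$, which
cannot lie in a plane. Hence $\varphi^*$ maps $\Pic S'\otimes\BQ$ onto
$\Pic S\otimes\BQ$. Comparing the corresponding linear systems, we see that
$\varphi$ induces a birational map $S\dashrightarrow S'$.

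All the fibers of $X\to S$ and $X'\to S'$ have dimension $n-2$. If the map
$S\dashrightarrow S'$ or its inverse contracted a curve, then $\varphi$ or
its inverse would contract a divisor. So neither contracts a curve, and
$S\simeq S'$. \qed
\medskip

{\bf Proof of Theorem 3}: Let $X$ be a very general member of $\cH$, and let
$L$ be an ample class. By (\ref{pic}) the class $L$ extends over $\cH$. It
defines a rational map $\cH\dashrightarrow\cM(X,L)$, which is dominant by
Lemma 13. The surface $S$ defines a dominant morphism $\cH\to Y_1(N)$. By
Lemma 14 this morphism is constant on a very general fiber of the first map.
So it factors through a dominant rational map
$\cM(X,L)\dashrightarrow X_1(N)$. The statement about birational manifolds
is again Lemma 14. Finally, $X_1(N)$ has positive genus for $N=11$ and for
all $N\geq13$. \qed
\bigskip

\end{document}
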